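\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dm}{\diamond}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The KPZ fixed point for local perturbations\\ of the discrete time TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider particle systems obtained from the discrete time totally asymmetric simple exclusion process (TASEP) by changing the update rule, with a small but fixed probability, in an arbitrary local way. In general such a system has no exact formula, no known stationary measure, no monotonicity and no last passage representation. We prove that it converges to the KPZ fixed point for general initial data, and that copies driven by the same noise converge jointly to the directed landscape evolution. In particular, the Tracy--Widom laws hold on an open set of local rules. The proof is a renormalization argument.
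\end{abstract}

\section{Introduction}

Kardar, Parisi and Zhang \cite{KPZ} predicted that the large scale fluctuations of a growing interface do not depend on the details of its local rule. In one dimension the limiting objects were identified through solvable models. Johansson \cite{J} found the GUE Tracy--Widom distribution in the discrete time TASEP with step initial data. Matetski, Quastel and Remenik \cite{MQR} solved the continuous time TASEP for general initial data and constructed its scaling limit, the KPZ fixed point. Dauvergne, Ortmann and Vir\'ag \cite{DOV} constructed the directed landscape, which couples the evolutions of all initial data.

The same limits were then found in other solvable models. Arai \cite{A} extended the formula of \cite{MQR} to two discrete time TASEPs and computed the pointwise limit of the kernels. Further variants are treated in \cite{MR}, the classical last passage models in \cite{DV}, and the ASEP and the stochastic six-vertex model in \cite{ACH}.

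Much less is known without solvability. One group of results lets the model degenerate as the scale grows, as for weak asymmetry \cite{DT} or thin rectangles \cite{BS,BM}. Another group uses an explicit stationary measure. It includes the fluctuation exponents of \cite{BKS,QV} and the closest work to ours, that of Quastel and Sarkar \cite{QS}, who compare finite range exclusion processes with the TASEP through their common Bernoulli measures. Dauvergne and Zhang \cite{DZ} deduce directed landscape convergence for those processes, with random initial data and in a TASEP-perturbative limiting regime. None of these results covers, for example, a TASEP whose jump probability has a slight generic dependence on the nearby sites.

In the renormalization picture of \cite{CQR}, the fixed point should be attracting. A small change of the rule should only change a few constants in the scaling. In this paper we prove this for every local perturbation of the discrete time TASEP with parallel update. The size of the perturbation does not depend on the time of observation.

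The proof has two parts, which are run together in an induction on the time scale.
\begin{enumerate}
\item For evolutions that are linear in the max-plus sense, the distance to the directed landscape decreases with the scale. We expand the effect of a local change around a contact point of two Brownian motions. Only four terms survive, and they are removed by adjusting the four scaling constants.
\item The perturbed dynamics is not linear, but it becomes linear at large scales. Two copies of the system agree exactly, up to a shift, along most of a geodesic. Errors are created only near the finitely many points where geodesics meet.
\end{enumerate}
We exchange time slabs one at a time, following the use of Lindeberg's method in \cite{DZ}, and we use the characterization theorem of that paper. We also rely on the rarity of disjoint geodesics \cite{H,BGH}. Our propagation of tail bounds is in the spirit of \cite{GH}.

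Sec.~\ref{s2} contains the models and the main result, Theorem~\ref{main}. Sec.~\ref{s3} collects properties of the directed landscape. Part 1 is carried out in Sec.~\ref{s4}. Part 2 and the induction are in Sec.~\ref{s5}. The appendices prove the estimates on the landscape and on the unperturbed TASEP.

\section{Models and results}\label{s2}

\subsection{Models}

A configuration is a sequence $\sx(k)\in\Z\cup\{+\infty\}$, $k\in\Z$, with $\sx(k)\le\sx(k-1)-1$. Particles at $+\infty$ never move. Particle $k$ carries a mark $\omega_{t,k}$ at time $t$. The marks are i.i.d., and each mark determines a Bernoulli variable $\xi_{t,k}$ with mean $p\in(0,1)$.

\subsubsection{Discrete time TASEP with parallel update}
Each particle whose right neighboring site is empty jumps there with probability $p$:
\begin{equation}\label{tasep}
\sx_{t+1}(k)=\min\{\sx_t(k)+\xi_{t,k},\ \sx_t(k-1)-1\}.
\end{equation}

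\subsubsection{Local perturbations}
\begin{definition}
A \emph{local rule of range $r$} prescribes the jump $\sx_{t+1}(k)-\sx_t(k)\in[-r,r]$ as a fixed function of the marks $\omega_{t,k-r},\dots,\omega_{t,k+r}$ and of the occupation of the sites $\sx_t(k)-r,\dots,\sx_t(k)+r$. It must map configurations to configurations. It is a \emph{$\theta$-perturbation} if there is a set of exceptional marks, of probability at most $\theta$, such that \eqref{tasep} holds whenever none of these $2r+1$ marks is exceptional.
\end{definition}

For example, let an unblocked particle jump with a probability that is any function of the sites within distance $r$, with values in $[p-\theta/2,p+\theta/2]$. With uniform marks this is a $\theta$-perturbation. One may also add rare long jumps, backward jumps or pushes, with any local resolution of conflicts.

\subsection{Results}

Let $\mathcal L(x,s;y,t)$ be the directed landscape. Let UC be the space of upper semicontinuous functions $\mathfrak h:\R\to[-\infty,\infty)$, $\mathfrak h\not\equiv-\infty$, with $\mathfrak h(x)\le C(1+|x|)$. Convergence in UC means local convergence of hypographs with a common $C$. The KPZ fixed point started from $\mathfrak h_0$ is \cite{MQR,NQR}
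\begin{equation}\label{fp}
\mathfrak h(t,y)=\sup_x\,[\mathfrak h_0(x)+\mathcal L(x,0;y,t)].
\end{equation}
Given a direction $\mu$ and constants $\alpha,\lambda>0$ and $v,b$, put
\begin{equation}\label{scaling}
\mathfrak h^T(t,x)=-\frac{\sx_{\lfloor Tt\rfloor}\big(\lfloor\mu Tt+\lambda T^{2/3}x\rfloor\big)-vTt+b\lambda T^{2/3}x}{\alpha T^{1/3}}.
\end{equation}

\begin{theorem}\label{main}
Let $p\in(0,1)$, $r\ge1$ and $[\mu_1,\mu_2]\subset(0,p)$. There is $\theta_0>0$ with the following property. For every $\theta_0$-perturbation of range $r$ and every $\mu\in[\mu_1,\mu_2]$, there are constants $\alpha,\lambda>0$, $b>1$ and $v$ such that, if $\mathfrak h^T(0,\cdot)\to\mathfrak h_0$ in {\rm UC}, then $\mathfrak h^T$ converges in law to \eqref{fp} as $T\to\infty$, uniformly on compact subsets of $(0,\infty)\times\R$.

The convergence holds jointly, with a single $\mathcal L$, for finitely many initial data and starting times driven by the same marks.
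\end{theorem}

The interval $(0,p)$ is the whole rarefaction fan of \eqref{tasep}, and $1/b$ is the particle density.

\begin{corollary}\label{cor}
In this setting,
\[
\lim_{T\to\infty}\P\big(\sx_T(\lfloor\mu T\rfloor)\ge vT-\alpha T^{1/3}s\big)=
\begin{cases}
F_{\rm GUE}(s)&\text{if $\sx_0(k)=-k$ for $k\ge0$ and $+\infty$ for $k<0$,}\\
F_{\rm GOE}(2^{2/3}s)&\text{if $\sx_0(k)=-\lfloor bk\rfloor$.}
\end{cases}
\]
Given a compact set of densities in $(0,1)$, one can choose $\mu_1,\mu_2,\theta_0$ so that each of them equals $1/b$ for some $\mu$.
\end{corollary}

\begin{remark}
The proof uses compactness and gives no value for $\theta_0$. It says nothing about rules far from \eqref{tasep}.
\end{remark}

\section{The directed landscape}\label{s3}

\subsection{Notation}

Functions and kernels take values in $[-\infty,\infty)$. The \emph{support} of a function is the set where it is finite. Compactly supported functions are assumed bounded above. We write
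\[
(h\dm X)(y)=\sup_x[h(x)+X(x,y)],\qquad \br{h,X,g}=\sup_{x,y}[h(x)+X(x,y)+g(y)],
\]
and similarly $X\dm g$ and $X\dm X'$. A sequence of intermediate points in a composition is a \emph{chain}. We treat suprema as attained, since near-maximizers serve equally well. A kernel has \emph{rank one} if it has the form $a(x)+b(y)$. Two functions are \emph{$\ep$-close} if their hypographs are within Hausdorff distance $\ep$.

Put $Y_{s,t}(x,y)=\mathcal L(x,s;y,t)$ and $Y=Y_{0,1}$. Brownian motions have variance $2$ unless stated otherwise. In \emph{$\sigma$-units}, time, space and height are measured in multiples of $\sigma$, $\sigma^{2/3}$ and $\sigma^{1/3}$. A dyadic length is a power of $2$. A \emph{slab} is a time interval, and a \emph{cell} is a spatial interval of a grid. For a random kernel $X$ set
\[
\delta(h,g;a)=\P(\br{h,X,g}\le a)-\P(\br{h,Y,g}\le a),\qquad d_R(X)=\sup_{h,g}\int_0^1|\delta(h,g;a)|\,da,
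\]
where $h,g$ are supported in a common interval of length $R$. For a kernel $X_{s,t}$, $\delta$ is defined with $Y_{s,t}$.

A choice of $(\alpha,\lambda,v,b)$ in \eqref{scaling} is a \emph{frame}. A change of frame $\vt\in\R^4$ acts by
\[
(\vt X)_{s,t}(x,y)=e^{\vt_1}X_{s,t}(e^{\vt_2}x,e^{\vt_2}y)+\vt_3(y-x)+\vt_4(t-s).
\]
In $\sigma$-units its parameters become $(\vt_1,\vt_2,\sigma^{1/3}\vt_3,\sigma^{2/3}\vt_4)$.

Let $\mathbf t(X)\in\R^4$ consist of $\int_0^1\P(X(0,y)+y^2\le a)\,da$ for $y=0,\pm1$, and of $\int_1^2\P(X(0,0)\le a)\,da$. Each $Y(0,y)+y^2$ has the GUE Tracy--Widom law, whose density is smooth and positive. To first order, the two entries with $y=0$ determine $\vt_1,\vt_4$, and the others then determine $\vt_2,\vt_3$. Thus
\begin{equation}\label{diffeo}
\vt\mapsto\mathbf t(\vt Y)\ \text{ is a diffeomorphism near }0.
\end{equation}

\subsection{Known properties}

\begin{itemize}
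\item[(L1)] The landscape has independent increments and geodesics, and $Y_{r,t}=Y_{r,s}\dm Y_{s,t}$. Its law is invariant under translations, reflections, shears and changes of units. With probability at least $1-Ce^{-R}$, for all $0\le s<t\le2$ and all $x,y$,
\[
|Y_{s,t}(x,y)+(x-y)^2/(t-s)|\le R(t-s)^{1/4}\log^2(2+|x|+|y|).
\]
On a fixed compact subset of $\{s<t\}$, the H\"older-$1/4$ constant of $\mathcal L$ has tail at most $Ce^{-cm^{3/2}}$ \cite[Prop.~1.6, Lemma~10.2, Cor.~10.7]{DOV}.
\item[(L2)] The lengths of paths confined to vertical strips at positive mutual distance form independent families. See \cite[Prop.~2.6]{D} and \cite[Sec.~7]{GGH}.
\item[(L3)] Let $I,J$ be intervals of small length $d$. Two disjoint geodesics from $I\times\{0\}$ to $J\times\{1\}$ exist with probability at most $\frac12d^{7/5}$; the exponent in \cite{BGH} is $3/2-o(1)$. Otherwise $Y$ has rank one on $I\times J$, and almost surely all these geodesics share a segment of positive duration. (By \cite[Cor.~1.11]{DZ1} and metric composition, the two extreme geodesics cannot meet at only one time.)
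\item[(L4)] An event of Wiener probability $\ep$ on a unit interval has probability at most $C\ep^{1/2}$ for the increments of $Y(\cdot,0)$ on $[0,1]$ \cite[Thm.~1.1]{CHH}.
\item[(L5)] Let $\nu$ be the $\sigma$-finite law of two-sided Brownian motion plus a Lebesgue distributed constant. If $h\sim\nu$ and $h'=h\dm Y_{s,t}$, then $(h,h')$ can also be generated by taking $h'\sim\nu$ and
\[
h(x)=\inf_y[h'(y)-Y_{s,t}(x,y)],
\]
with $Y$ independent of $h'$. This is the limit, by \cite{MQR,NQR}, of the fact that the time reversal of the stationary continuous time TASEP is its mirror image.
\item[(L6)] Almost surely, the geodesics on $[0,t]$ with endpoints in a compact set have finitely many restrictions to $[\sigma,t-\sigma]$. Any two restrictions agree exactly on an interval, possibly empty. This follows from overlap convergence \cite[Lemmas~3.1, 3.3]{DSV} and the absence of geodesic bubbles \cite{B2}.
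\item[(L7)] The values of $Y$ are positively associated, and $a\mapsto\P(\br{h,Y,g}\le a)$ is log-concave. Both hold for exponential last passage percolation, by the inequalities of Harris and Pr\'ekopa, and pass to the limit \cite{DV}.
\end{itemize}

\subsection{Four estimates}

Here $R\ge2$ and all functions are supported in $[-R,R]$. The proofs are in Appendix~\ref{appA}.

\begin{lemma}\label{dens}
The variable $\br{h,Y,g}$ has a density whose supremum and total variation are at most $R^C$. If two such variables are at Wasserstein distance $\ep$, their laws are within $R^C\ep^{1/2}$ in total variation.
\end{lemma}

\begin{lemma}\label{feller}
If $h,h'$ are $\ep$-close, the laws of $h\dm Y$ and $h'\dm Y$ on $[-R,R]$ are within $R^C\ep^c$ in total variation.
\end{lemma}

\begin{lemma}\label{count}
Let $G$ be a Brownian motion or $Y\dm g$, and let $e^{-R}\le r\le1$. With probability at least $1-Ce^{-R}$, the set where $h+G$ is within $Rr^{1/2}$ of its supremum is covered by $R^C$ intervals of length $r$.
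\end{lemma}

\begin{lemma}\label{frame}
For $|\vt|\le1/10$ we have $d_R(\vt Y)\le R^C|\vt|$. Hence $d_R(\vt X)\le3d_{2R}(X)+R^C|\vt|$ for every $X$.
\end{lemma}

\section{Renormalization of linear models}\label{s4}

\subsection{Statement}

Let $\eta$ be small, and put
\[
\gamma=10^{-3},\qquad W=10\eta^{-\kappa},\qquad V=W^{1/2},\qquad M=\lfloor V^{1/C_1}\rfloor .
\]
The absolute constant $C_1$ is fixed in Lemma~\ref{tame}. The exponent $\kappa>0$ is chosen last, and exponents named $C,c$ never depend on it. A quantity is \emph{negligible} if it is $O(\eta^j)$ for every $j$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We omit negligible terms from formulas.

\begin{definition}
A \emph{linear model} is a family of random kernels $X_{s,t}$, for times in a grid of dyadic mesh in $(\eta^2/2,\eta^2]$. The kernels are independent over disjoint slabs and satisfy $X_{r,t}=X_{r,s}\dm X_{s,t}$. We require the following, where (H1) and (H2) are in $(t-s)$-units, $z=y-x$, and $q(z)=|z|\min(|z|,\eta^{-1/4})$.
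\begin{itemize}
\item[(H1)] W.o.p., whenever $x$ or $y$ lies in a given interval of length $\eta^{-5}$, we have $X_{s,t}(x,y)\le M-0.999q(z)$. If also $|z|\le\eta^{-1/4}$, then $X_{s,t}(x,y)\ge-M-1.001z^2$.
\item[(H2)] For dyadic $t-s$ there is a kernel $\tilde X\le X_{s,t}$ such that w.o.p.\ $X_{s,t}\le\max(\tilde X,-M^6)$ on that interval. The restrictions of $\tilde X$ to sets $S_i\times S_i$ are independent if the $S_i$ are $3M^7$ apart.
\item[(H3)] The law is invariant under some nonzero spatial shift of size at most $\eta^{3/2}$. A time shift changes the law only by a spatial shift.
\end{itemize}
Let $d^\sigma$ be the value of $d_V$ for a slab of length $\sigma$, in $\sigma$-units. The model is \emph{$\bar\eta$-accurate} if $d^\sigma\le\bar\eta\sigma^{-\gamma}$ for all dyadic $\sigma\in[\eta^2,1/2]$.
\end{definition}

By (L1), (L2) and Lemma~\ref{frame}, $\vt Y$ is a $W^C\eta$-accurate linear model when $|\vt|\le\eta$.

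\begin{proposition}\label{RG}
Let $\kappa$ be small enough, and then $\eta$ small enough in terms of the constants implicit in {\rm(H1), (H2)}. Let $X$ be an $\bar\eta$-accurate linear model, with $\eta\le\bar\eta\le\eta^{3/4}$. Let $\sigma_*$ be the largest dyadic length at most $W^{-50}$.
\begin{itemize}
\item[(a)] For $t=1/2$ and $t=1$, in $t$-units, $d_W(X_{0,t})\le W^{101}(d^{\sigma_*}+\eta)$.
\item[(b)] If $\mathbf t(\vt X_{0,1})=\mathbf t(\vt Y)$ for some $|\vt|\le\eta^{1/2}$, then $d_W(X_{0,1})\le W^C\eta^c\bar\eta$.
\end{itemize}
\end{proposition}

\subsection{Localization in one slab}

Work in $\sigma$-units. Let $h,g$ be supported in an interval $J$, cut into unit cells. Let $\bar h_i,\bar g_i$ be the suprema over cell $i$, and let $m=\max_i(\bar h_i+\bar g_i)$. Let $N_a$ be the union of the cells with $\bar h_i+\bar g_i\ge a-M^5$, and put $N=N_{m-2M^5}$.

The \emph{clusters} at level $a$ are the components of the $M^8$-neighborhood of $N_a$. For a cluster $\mathsf c$, let $h_{\mathsf c},g_{\mathsf c}$ be the restrictions to the $M^3$-neighborhood of $N_a\cap\mathsf c$. The pair $(h,g)$ is \emph{tame} if one of the sequences $\bar h,\bar g$ is $M^2$-Lipschitz on $J$ and all clusters at level $m-2M^5$ have length at most $V$.

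\begin{lemma}\label{cluster}
Let $(h,g)$ be tame, and let $X$ be the kernel of a slab of length $\sigma$, for the model or for the landscape. Then w.o.p.\ $|\br{h,X,g}-m|\le M^4$, and for $a\ge m-M^5$,
\begin{equation}\label{prod}
\P(\br{h,X,g}\le a)=\prod_{\mathsf c}\P(\br{h_{\mathsf c},X,g_{\mathsf c}}\le a).
\end{equation}
This formula holds with the same clusters if $h$ is replaced by $h'$ with $|\bar h'-\bar h|\le1$. Moreover
\begin{equation}\label{oneslab}
\int|\delta(h,g;a)|\,da\le M^6|N|\,d^\sigma,
\end{equation}
where the integral is over any interval of length at most $\eta^{-1}$.
\end{lemma}

\begin{proof}
The cell attaining $m$ gives the lower bound. Say $\bar g$ is Lipschitz. If $x,y$ lie in cells $i,j$ and $n=|i-j|$, then (H1) gives
\[
h(x)+X(x,y)+g(y)\le\bar h_i+\bar g_i+M^2n+M-0.999q((n-1)_+)\le\bar h_i+\bar g_i+M^4/2 .
\]
If the left side exceeds $a-1$, then cell $i$ lies in $N_a$, $n\le M^3$ and $X(x,y)>-M^6$. So (H2) gives \eqref{prod}. In \eqref{oneslab} only $|a-m|\le M^4$ matters. As $a$ decreases, each cell entering $N_a$ creates one new pair $(h_{\mathsf c},g_{\mathsf c})$. So at most $|N|$ pairs occur, and each contributes at most $3M^4d^\sigma$.
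\end{proof}

\begin{lemma}\label{tame}
Let $R\ge W$ and let $\sigma\in[\eta,R^{-50}]$ be dyadic. Let $g$ be obtained from a function supported in $[-R,R]$ by running $X$ or $Y$ backward for a time in $[1/(3R),1]$. Let $h$ be independent of this evolution. Restrict both to $J=[-R^2,R^2]$. Then w.o.p.\ $(h,g)$ is tame in $\sigma$-units.

This remains true if one member of the pair is replaced by a maximum of three such functions, shifted by arbitrary constants. The roles of $h$ and $g$ can be exchanged.
\end{lemma}

\begin{proof}
Follow an optimal chain for $g(x)$, $|x|\le2R^2$. By (H1) it stays in $[-R^3,R^3]$. Let $z,z'$ be its displacements after dyadic times $s$ and $s/2$, in $s$-units. Compare the lower bound in (H1) for the whole with the upper bounds for the halves. This gives
\[
0.999\big(z^2+4(z'-z/2)^2\big)\le1.001z^2+3M,\qquad\text{so}\qquad 2^{2/3}|z'|\le0.9|z|+2\sqrt M .
\]
For the largest $s$ we have $|z|\le R^4$. Iterating, $|z|\le21\sqrt M$ for all $s\le R^{-40}$. A point within distance $2$ of $x$ can join the chain after time $s$ at a cost $CM$. So $\bar g$ is $M^2$-Lipschitz in $s$-units for all these $s$.

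Next take a dyadic $\sigma'\asymp M^{C_2}\sigma$ and write $g=X'\dm g'$, where $X'$ is a slab of length $\sigma'$. Cut $J$ into blocks of length about $M^8$ in $\sigma'$-units. For a block $B$, the maximum of $\bar h_i+\bar g_i$ over $B$ is $\br{\bar h|_B,X',g'}$. As in Lemma~\ref{cluster}, w.o.p.\ we may restrict $g'$ to the $M^3$-neighborhood of $B$ and replace $X'$ by $\tilde X'$. Given $h$ and $g'$, the resulting variables for blocks of the same parity are independent.

Use Lemma~\ref{dens} and $d^{\sigma'}\le\eta^{1/2}$. If $C_2$ is large, each of these variables lies in a given interval of length $6M^5$, in $\sigma$-units, with probability at most $1/M$. All blocks meeting $N$ have maxima within $3M^5$ of each other. Hence w.o.p.\ fewer than $M/10$ of any $M$ consecutive blocks meet $N$. For a maximum of three functions, $N$ lies in the union of three such sets. So clusters are shorter than $M+2$ blocks, which is less than $V$ if $C_1$ is large.
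\end{proof}

\subsection{Comparison over many slabs}

\begin{lemma}\label{compare}
Let $R\ge W$, and let $t\le1$ be a positive multiple of a dyadic length at least $1/R$. Let $h,g,g_1,\dots,g_k$, with $k\le R$, be supported in $[-R,R]$.
\begin{itemize}
\item[(a)] For $X_{0,t}$ and dyadic $\sigma\in[\eta,R^{-50}]$, we have $\int_0^1|\delta(h,g;a)|\,da\le\sigma^{-2}d^\sigma$.
\item[(b)] If $R\le\eta^{-c}$, the vectors $(\br{h,X_{0,t},g_j})_j$ and $(\br{h,Y_{0,t},g_j})_j$ can be coupled to agree within $1/R$, except with probability $1/R$.
\end{itemize}
\end{lemma}

\begin{proof}
Replace $Y$ by $X$ one slab of length $\sigma$ at a time, starting at time $0$. The slab being replaced lies between a forward profile evolved by $X$ and an independent backward profile evolved by $Y$. By (H1) both can be restricted to $[-R^2,R^2]$. One of them has evolved for time at least $t/3$, so the pair is tame. Summing \eqref{oneslab} with $|N|\le3R^2\sigma^{-2/3}$ gives (a).

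For (b), let $G:\R^k\to[0,1]$ have partial derivatives of order at most $4$ bounded by $CR^4$. At one replacement the $j$th coordinate is $m_j+\Delta_j$. Here $m_j$ is determined outside the slab, and w.o.p.\ $|\Delta_j|\le a_0:=M^4\sigma^{1/3}$. Expand $G$ to third order at $(m_j)$. For $i\le3$,
\[
\prod_{l\le i}(a_0-\Delta_{j_l})=\int_{[-a_0,a_0]^i}\1\{\Delta_{j_l}\le a_l\text{ for all }l\}\,da .
\]
The event concerns the single backward profile $\max_l(g_{j_l}-m_{j_l}-a_l)$, where the $g_j$ now denote the evolved profiles. Integrate first in the diagonal direction and use \eqref{oneslab}. The moments of order at most $3$ for $X$ and $Y$ then differ by at most $\sigma^{-1}d^\sigma$. The total error is at most $R^C(\sigma^{-2}\eta^{1/2}+\sigma^{1/3})$. Take $\sigma$ to be a large power of $1/R$, apply this to mollified indicators, and use Strassen's theorem.
\end{proof}

Part (a) proves Proposition~\ref{RG}(a). The next lemma says that $\delta/\bar\eta$ is equicontinuous.

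\begin{lemma}\label{equi}
Let $h,h',g$ be supported in $[-W^3,W^3]$, with $h,h'$ $\ep$-close. Then for $X_{0,1}$,
\[
\int_0^1|\delta(h,g;a)-\delta(h',g;a)|\,da\le W^C(\ep+\eta)^c\,\bar\eta .
\]
The same holds for a change of $g$.
\end{lemma}

\begin{proof}
Let $\sigma$ be dyadic and comparable to a small power of $\ep+\eta$. By Lemma~\ref{compare}(a) we may assume $\sigma\le W^{-150}$. Write
\[
\delta(h,g;a)=\E\,\delta_{0,\sigma}(h,X_{\sigma,1}\dm g;a)+\E\,\delta_{\sigma,1}(h\dm Y_{0,\sigma},g;a),
\]
where subscripts indicate the slab.

By \eqref{oneslab} the first term has integral at most $\sigma^{1/3}M^6d^\sigma\,\E|N|$. Apply Lemma~\ref{compare}(b) with $R=\sigma^{-2}$ to the cell suprema of $X_{\sigma,1}\dm g$, and then Lemma~\ref{count}. This gives $\E|N|\le W^C$. So the first term contributes at most $W^C\sigma^{1/3-\gamma}\bar\eta$, for both $h$ and $h'$.

In the second term we may restrict $h\dm Y_{0,\sigma}$ to $[-W^6,W^6]$. On such functions $\int_0^1|\delta_{\sigma,1}|\le\sigma^{-C}\bar\eta$, by Lemma~\ref{compare}(a). By Lemma~\ref{feller}, replacing $h$ by $h'$ changes the second term by at most $\sigma^{-C}\ep^c\bar\eta$.
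\end{proof}

These lemmas use only slabs of length at least $\eta$, and the bound $d^\sigma\le\eta^{1/2}$ in place of $\bar\eta\le\eta^{3/4}$. So they also apply inside a slab of length $\tau\ge\eta$, in $\tau$-units, with $\bar\eta\tau^{-\gamma}$ in place of $\bar\eta$.

\subsection{Expansion at a contact point}

Choose small absolute constants $c_1$ and then $c_2$, and put
\[
\tau\asymp\eta^{c_1}\ \text{(dyadic)},\qquad \ell=\tau^{2/3},\qquad \ep=\tau^{c_2},\qquad K=\lceil\ep^{-30}\rceil,\qquad w=K\ell .
\]
We take $c_2$ so small that every factor $K^C$ below is at most $\ell^{-1/4}$, and $\kappa$ so small that $W^4\le1/\ep$.

A \emph{test} is a triple $(h,g,\varphi)$. Here $h,g$ are supported in $[-W,W]$ and have supremum $0$, while $|\varphi|\le2$ and $\varphi$ vanishes outside an interval of length $2$ in $[-6W^2,\infty)$. Lower levels are negligible by (H1). Define a function on tests by
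\[
D_X(h,g,\varphi)=\int\varphi(a)\,\delta(h,g;a)\,da .
\]

\subsubsection{Smoothed data}

On $[-W^3,W^3]$ let $h^\flat(x)=\sup_y[\max(h(y),-W^3)-W^3|x-y|/\ep]$. Let $(x_j)$ be a grid of mesh about $\ep^3$ in this interval. Let $h_0$ be random, with $\nu$-density $f((h_0(x_j))_j)$, where
\[
f(m)\propto\exp\Big(-\ep^{-10}\sum_j|m_j-h^\flat(x_j)|\Big).
\]
There are at most $\ep^{-4}$ grid points. The $\nu$-density of the grid values is at most $\exp(\ep^{-8})$, and it is at least $\exp(-\ep^{-8})$ within distance $1$ of $h^\flat$. It follows that w.o.p.\ $|h_0-h^\flat|\le\ep$ on $[-W^3,W^3]$.

Define $g_1$ from $g$ in the same way, independently. Put $h_t=h_0\dm Y_{0,t}$ and $g_t=Y_{t,1}\dm g_1$, and let $J_0=[-W^2,W^2]$. By (L1), w.o.p.\ these profiles are unchanged on $J_0$ if the data are restricted to $[-W^3,W^3]$. For the restricted data, w.o.p.
\begin{equation}\label{confine}
h_t+g_t\le-W^3/2\quad\text{outside }\tfrac13J_0 .
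\end{equation}

By (L5), the law of $(h_t,g_t)$ is obtained as follows. Sample $(h,g)$ from $\nu\otimes\nu$, together with independent landscapes. Then apply the weight
\begin{equation}\label{weight}
F=f\Big(\big(\inf_z[h(z)-\beta_j(z)]\big)_j\Big)\times(\text{the same for }g),\qquad \beta_j=Y_{0,t}(x_j,\cdot).
\end{equation}
For $t=0$, $\beta_j$ is $0$ at $x_j$ and $-\infty$ elsewhere. The function $\log F$ is $K^{1/2}$-Lipschitz in the uniform norm. The integral of $F$ over the two additive constants is at most $\exp(K^{1/2})$, whatever the increments are.

Call an event \emph{rare} if it depends only on increments and landscapes and has unweighted probability at most $e^{-cK}$. Rare events are then negligible, also after any modification of the increments inside $F$. For example, it is rare that $h$ or $g$ oscillates by more than $Kr^{1/2}$ on an interval of length $4r$.

The weight depends on minima of $h-\beta_j$, while our observable depends on the maximum of $h+g$. The next lemma shows that the two are seldom at the same place. Let $\mathsf A_y$ be the event that $h+g\le(h+g)(y)+K^4r^{1/2}$ on $J_0$. Let $\hat F_y$ be the weight after $h,g$ are replaced by their linear interpolations on $[y-2r,y+2r]$. Sums over $y$ run over $\ell\Z\cap\frac12J_0$.

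\begin{lemma}\label{twoarm}
For $w\le r\le K^{-5}$, after removing rare events, the unweighted integrals satisfy
\[
\sum_y\int|F-\hat F_y|\,\1_{\mathsf A_y}\le K^Cr^{5/2}/\ell .
\]
\end{lemma}

\begin{proof}
Off a rare event, $|F-\hat F_y|\le K^2r^{1/2}F$. The difference vanishes unless one of the infima in \eqref{weight} changes. By symmetry and a union bound, fix one $\beta=\beta_j$ belonging to $h$. Also restrict $y$ to the middle third of an interval $J'$ of length $K^{-4}$. Put $\beta^*(y)=\sup_{|z-y|\le2r}\beta(z)$. A change of the infimum implies that $\beta^*(y)$ is finite and that
\[
\mathsf B_y=\{h(z)-h(y)\ge\beta(z)-\beta^*(y)-2Kr^{1/2}\text{ for all }z\in J'\}
\]
occurs. Condition on the landscapes, on the paths to the left of $J'$, and on their increments to the right of $J'$. Since $\log F$ is Lipschitz, off a rare event the increments on $J'$ have a bounded density with respect to Wiener measure.

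Let $\mathsf A'_y\supset\mathsf A_y$ be defined with $J'$ in place of $J_0$. Under Wiener measure, the increments of $h$ and $g$ from $y$ have nonnegative covariances, so they are associated \cite{P}. The event $\mathsf A'_y$ is decreasing in them and $\mathsf B_y$ is increasing. The reflection principle on both sides of $y$ gives $\P(\mathsf A_y')\le K^Cr$. Lemma~\ref{count} gives $\sum_y\P(\mathsf B_y)\le K^Cr/\ell$. Hence $\sum_y\P(\mathsf A'_y\cap\mathsf B_y)\le K^Cr^2/\ell$.
\end{proof}

\subsubsection{Local functionals}

Put $u=a-h-g$ and $v=h-g$. Under $\nu\otimes\nu$ these are independent Brownian motions of variance $4$.

A \emph{local functional} is a function $\Psi(u,v)$ of the paths on $[-w,w]$, bounded by a constant and invariant under adding a constant to $v$. It must vanish unless
\begin{equation}\label{cutoff}
u_\pm:=u(\pm w)\in[0,K^2\ell^{1/2}]\quad\text{and}\quad|\Delta|\le K^2\ell^{1/2},\quad\text{where }\Delta=v(w)-v(-w).
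\end{equation}
Its norm is $\|\Psi\|=\ell^{-1/2}\sup_{u,v}\int|\Psi(u+a,v)|\,da$. It defines a signed measure
\[
k(du_-,du_+,d\Delta)=du_-\,\E_{u_-}[\Psi;\,du_+,\,d\Delta]
\]
of total variation at most $\ell^{1/2}\|\Psi\|$. The \emph{moments} of $\Psi$ are the $k$-integrals of
\begin{equation}\label{moments}
u_-u_+,\qquad u_-u_+\Delta,\qquad u_-u_+\Delta^2,\qquad u_-^3u_+,\qquad u_-u_+^3 .
\end{equation}
Let $\Psi^y$ be the translate to $y$, and let $O_{y,r}$ be the indicator that $u\ge0$ on $J_0\setminus[y-r,y+r]$. The \emph{response} of $\Psi$ is the following function on tests:
\[
\mathcal R\Psi=\sum_{t\in\tau\Z\cap(0,1]}\ \sum_y\int\varphi(a)\,\E\big[(\Psi^yO_{y,w})(a-h_t-g_t,\ h_t-g_t)\big]\,da .
\]

\begin{lemma}\label{expansion}
There is a space $\Lambda$ of functions on tests, of dimension at most $4$, such that every $\mathcal R\Psi$ with $\|\Psi\|\le\ell$ is within $K^C\ell^{1/2}\|\Psi\|$ of $\Lambda$ in the supremum norm.
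\end{lemma}

\begin{proof}
First suppose that the five moments vanish. For $r=2^iw$, let $\Psi_r$ be the $\nu\otimes\nu$-conditional expectation of
\[
\Psi\cdot\1\{u(z)\ge0\text{ for }w\le|z|\le r\},
\]
given the paths outside $(-r,r)$. For $r=w$ put $\Psi_w=\Psi$ instead.

Let $\phi_s$ be the heat kernel of variance $4s$, and $\phi^+_s$ the kernel killed at $0$. Put $U_\pm=u(\pm r)$ and $\Delta_r=v(r)-v(-r)$. Then
\[
\Psi_r=\frac{\int\phi^+_{r-w}(U_-,u_-)\,\phi^+_{r-w}(u_+,U_+)\,\phi_{2r-2w}(\Delta_r-\Delta)\,dk}{\phi_{2r}(U_+-U_-)\,\phi_{2r}(\Delta_r)} .
\]
Off a rare event, $|U_+-U_-|$ and $|\Delta_r|$ are at most $2Kr^{1/2}$. Then $\Psi_r$ is negligible unless $0\le U_\pm\le K^3r^{1/2}$, because the bridge must descend to the range \eqref{cutoff}.

Let $r\ge K^{12}\ell$, and expand the integrand in $(u_-,u_+,\Delta)$ to total degree $4$. It is odd in $u_-$ and in $u_+$, so only the monomials \eqref{moments} appear. The remainder is at most
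\[
K^C(\ell/r)^{5/2}r^{-3/2}\exp\big(-(U_-^2+U_+^2)/8r-\Delta_r^2/16r\big).
\]
This Gaussian factor is at most the one in the denominator. Integration over $a$ gives
\begin{equation}\label{decay}
\int|\Psi_r|\,da\le K^C\ell^3r^{-5/2}\|\Psi\| .
\end{equation}
For $r<K^{12}\ell$, \eqref{decay} follows from Jensen's inequality.

Now telescope in $r$. The difference $\Psi^y_rO_{y,r}-\Psi^y_{2r}O_{y,2r}$ has conditional mean zero given the paths outside $(y-2r,y+2r)$. So its weight $F$ may be replaced by $F-\hat F_y$. Up to rare events and negligible terms, the difference vanishes off $\mathsf A_y$. By \eqref{decay} and Lemma~\ref{twoarm}, each pair $(t,r)$ contributes at most $K^C\ell^2\|\Psi\|$. The last term, with $r\asymp K^{-5}$, obeys the same bound by \eqref{decay} alone. There are $\ell^{-3/2}$ values of $t$ and at most $K$ values of $r$. Hence $|\mathcal R\Psi|\le K^C\ell^{1/2}\|\Psi\|$.

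To treat general moments, choose $\Psi^{(1)},\dots,\Psi^{(4)}$ as fixed bounded functions of $w^{-1/2}(u_-,u_+,\Delta)\in[0,1]^3$, such that only the $j$th moment of $\Psi^{(j)}$ is nonzero. For an interval $I$, let $\chi_I$ be the indicator that $u\in[0,w^{1/2}]$ at both ends of $I$. Let
\[
\Psi^{(5)}=\chi_{[0,w]}\1\{u\ge0\text{ on }[-w,0]\}-\chi_{[-w,0]}\1\{u\ge0\text{ on }[0,w]\},
\]
with the cutoff \eqref{cutoff} imposed. The cutoff matters only on a rare event. So the sum over $y$ in $\mathcal R\Psi^{(5)}$ telescopes, and $\mathcal R\Psi^{(5)}$ is negligible by \eqref{confine}.

By symmetry the moments of $\Psi^{(5)}$ are $(0,0,0,c_*,-c_*)$. The killed semigroup at time $w$ maps $u$ to $u$ and $u^3$ to $u^3+12wu$, so $c_*\asymp w^{5/2}$. Thus we can cancel all moments of $\Psi$ by subtracting $\sum_{j\le5}b_j\Psi^{(j)}$ with $|b_j|\le K^C\|\Psi\|$. Take $\Lambda$ to be the span of $\mathcal R\Psi^{(1)},\dots,\mathcal R\Psi^{(4)}$.
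\end{proof}

\subsection{Proof of Proposition~\ref{RG}(b)}

We first show that
\begin{equation}\label{rankfour}
\operatorname{dist}(D_X,\Lambda)\le W^C\eta^c\bar\eta .
\end{equation}

\emph{Step 1: smoothing.} By (H1), replacing $h,g$ by their maxima with $-W^3$ on $[-W^3,W^3]$ has a negligible effect. By Lemma~\ref{equi} we may then use the restrictions of $h_0,g_1$ to this interval, at a cost $W^C\ep^c\bar\eta$.

\emph{Step 2: linearization.} Replace slabs of length $\tau$ one at a time, as in Lemma~\ref{compare}. The slab $[t-\tau,t]$ contributes $\int\varphi\,\E\delta(h^X,g;a)\,da$, where $h^X$ is evolved by $X$ and $g=g_t$. Let $h=h_{t-\tau}$, and let $\ep'$ be a large power of $\tau$.

Apply Lemma~\ref{compare}(b) to the suprema over a fine subdivision of the cells. This couples $h^X$ and $h$ so that, except with probability $\ep'$, they are $\ep'$-close on every cell, in $\tau$-units. On the exceptional event use \eqref{oneslab}. Otherwise use \eqref{prod} with the clusters of $(h,g)$. Write $\delta_{\mathsf c}=\delta(h^X_{\mathsf c},g_{\mathsf c};a)$. The difference of the two products is
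\[
\sum_{\mathsf c}\delta_{\mathsf c}\prod_{\mathsf c'\ne\mathsf c}\P(\br{h^X_{\mathsf c'},Y,g_{\mathsf c'}}\le a)+O\Big(\sum_{\mathsf c\ne\mathsf c'}|\delta_{\mathsf c}||\delta_{\mathsf c'}|\Big).
\]
Lemma~\ref{dens} and monotonicity in $a$ give $\sup_a|\delta_{\mathsf c}|\le V^C(d^\tau)^{1/2}$, which controls the last term.

Replace $h^X$ by $h$, using Lemma~\ref{equi} for $\delta_{\mathsf c}$ and Lemma~\ref{feller} for the other factors. By Lemma~\ref{equi} we may also replace $\delta$ by its average $\bar\delta$ over one period in (H3). This average is translation invariant and is the same for all slabs. The total error is at most $\tau^{-C}(\ep'+\eta)^c\bar\eta$. This is at most $\tau\bar\eta$ if the power in $\ep'$ is large and then $c_1$ is small.

\emph{Step 3: locality.} Let $h'=h_t$ and $u=a-h'-g$. By the proof of Lemma~\ref{cluster}, the product over $\mathsf c'\ne\mathsf c$ is the conditional probability, given $(h,g)$, that $u\ge0$ outside $\mathsf c$.

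Suppose that a cluster $\mathsf c$ at level $a$ has left end $y$ and length at most $V\ell$, and that $\bar h+\bar g\le a+M^5\ell^{1/2}$ on it. Then put
\[
\Theta^y=\bar\delta(h_{\mathsf c},g_{\mathsf c};a)\,\1\{u\ge0\text{ on }[y-w,y+w]\setminus\mathsf c\}.
\]
Otherwise put $\Theta^y=0$. By \eqref{confine}, the slab contributes $\sum_y\int\varphi\,\E[\Theta^yO_{y,w}]\,da$. Levels below the range of \eqref{prod} add a negligible amount, since the maximal cell then lies outside $\mathsf c$ and violates $u\ge0$ w.o.p.

The variable $\Theta^y$ depends on $h$ only within $2V\ell$ of $y$. As $a$ varies, at most $2V$ pairs $(h_{\mathsf c},g_{\mathsf c})$ occur, each for an interval of levels of length at most $2M^5\ell^{1/2}$. Therefore
\begin{equation}\label{theta}
\int|\Theta^y|\,da\le V^2\ell^{1/2}d^\tau .
\end{equation}

\emph{Step 4: elimination of $h$.} By (L5), generate $h$ from $h'\sim\nu$ through an independent slab $Y^*$, and apply the weight \eqref{weight} to $(h,g)$. By (L1), the following hold off a rare event.
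\begin{itemize}
\item $|h-h'|\le K\ell^{1/2}$ on $J_0$.
\item Within $w/4$ of $y$, the values of $h$ are given by $Y^*$-paths that stay within $w/2$ of $y$.
\item At distance at least $2w$ from $y$, they are given by paths that avoid $[y-w,y+w]$.
\end{itemize}
Use the first family of paths to compute $\Theta^y$, and the second to compute $\hat F_y$ with $r=w$. By (L2), $\Theta^y$ and $\hat F_y$ are then independent given everything except $Y^*$.

Let $\Psi^y$ be the average of $\Theta^y$ over $Y^*$, with the cutoff \eqref{cutoff}, which matters only on a rare event. It is a local functional of $(u,h'-g)$, and it does not depend on $t$ or on the test. By \eqref{theta}, $\|\Psi\|\le V^2d^\tau$.

Replace $F$ by $\hat F_y$, then $\Theta^y$ by $\Psi^y$, and then $\hat F_y$ by $F$. Off a rare event, both integrands vanish outside $\mathsf A_y$. By Lemma~\ref{twoarm} and \eqref{theta}, the cost is $K^C\ell^2d^\tau$ per slab. Thus
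\[
|D_X-\mathcal R\Psi|\le\big(W^C\ep^c+\tau+K^C\ell^{1/2}\tau^{-\gamma}\big)\bar\eta .
\]
Lemma~\ref{expansion} now gives \eqref{rankfour}.

\emph{Step 5: identification of $\Lambda$.} Let $\vt^{(j)}$ be $\eta$ times the $j$th unit vector, and apply \eqref{rankfour} to the four models $\vt^{(j)}Y$. The functions $D_{\vt^{(j)}Y}/\eta$ are bounded by $W^C$ and lie within $W^C\eta^c$ of $\Lambda$.

The entries of $\mathbf t(\vt X_{0,1})-\mathbf t(\vt Y)$ are the values of $D_X$ on four tests. By \eqref{diffeo}, the values of the four functions above on these tests form a matrix with bounded inverse. Their approximants in $\Lambda$ are therefore a basis of $\Lambda$. So every element of $\Lambda$ is bounded by $W^C$ times its largest value on the four tests. Since $D_X$ vanishes on them, \eqref{rankfour} gives $|D_X|\le W^C\eta^c\bar\eta$. By (H3) this bounds $d_W(X_{0,1})$. \qed

\section{Asymptotics}\label{s5}

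\subsection{Upper and lower kernels}

We return to the particle system and put $h=-\sx$. Let $\Phi_{s,t}$ be the random map that evolves $h$ from time $s$ to time $t$. It commutes with adding constants. Let $\mathsf w(j,k)=k-j$ for $k\ge j$, and $-\infty$ otherwise. The step kernel and the lower kernel are
\[
S_{s,t}(j,\cdot)=\Phi_{s,t}\mathsf w(j,\cdot),\qquad X_{s,t}(j,k)=\inf\{\Phi_{s,t}h(k):h(j)=0\}.
\]
Then $X_{r,t}\ge X_{r,s}\dm X_{s,t}$ and $\mathsf w\dm X=X$.

For two configurations, let $E(h,h')$ equal $\max(h,h')$ where $h\ne h'$, and $-\infty$ elsewhere. It records the heights of the \emph{discrepancies}. A kernel $Z$ \emph{dominates} $\Phi$ if $\mathsf w\dm Z=Z$ and
\begin{equation}\label{dom}
E(\Phi h,\Phi h')\le E(h,h')\dm Z\qquad\text{for all }h,h'.
\end{equation}
Domination is preserved by composition. Taking $h'=h-1$ gives
\begin{equation}\label{sandwich}
h\dm X\le\Phi h\le h\dm Z,\qquad X\le S\le Z .
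\end{equation}

One time step is dominated by $\mathsf w\dm Z'$, defined as follows. If no mark within distance $r$ of $k$ is exceptional, put $Z'(k,k)=-\xi_{t,k}$ and $Z'(k-1,k)=1$. Otherwise put $Z'(j,k)=2r$ for $|j-k|\le r$. All other entries are $-\infty$. In the second case \eqref{dom} holds because a new discrepancy needs an old one within distance $r$. For the TASEP, $X=S=Z$.

We will use the following \emph{screening principle}. Let $f_0,\dots,f_t$ be any configurations, and let $Z_{s,t}$ dominate $\Phi_{s,t}$. Suppose that
\begin{equation}\label{screen}
\big(E(f_s,\Phi_{s-1,s}f_{s-1})\dm Z_{s,t}\big)(y)<a\qquad\text{for }1\le s\le t.
\end{equation}
Then $f_t(y)$ and $\Phi_{0,t}f_0(y)$ are equal or both less than $a$. Indeed, this holds for each consecutive pair of the values $\Phi_{s,t}f_s(y)$.

From now on we use the coordinates \eqref{scaling}, so that kernels are defined on $\R^2$.

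\subsection{The induction}

Fix dyadic times $t_0\le T_0\le T_1$ and put
\[
\eta_t=\min\{1,(t/T_0)^{-\gamma}\},\qquad W_t=10\eta_t^{-\kappa},\qquad \epsilon_t=\eta_t^{50},\qquad \psi(m)=e^{-(\log m)^2}.
\]
Let $d$ be a small and $n\ge512$ a large absolute constant, with $n$ dyadic. They are fixed below.

\begin{definition}
Consider a slab of length $t$ in $t$-units, and intervals $I,J$. A configuration $f$ is \emph{anchored} at $y\in J$ if $\Phi f(y)$ is finite and
\begin{align*}
f(x)+X(x,y)&\le\Phi f(y)-\epsilon_t^{1/2}&&\text{for }x\notin I,\\
f(x)&\le\Phi f(y)+W_t\operatorname{dist}(x,I)/10&&\text{for }\operatorname{dist}(x,I)>W_t .
\end{align*}
The pair $(I,J)$ is \emph{rigid} if $\Phi f-\Phi f'$ has the same value at $y,y'\in J$ whenever both $f,f'$ are anchored at both points.
\end{definition}

For each dyadic $t$ we construct a frame, and a dominating kernel $Z$ for each dyadic slab of length $t$. The kernel depends only on the marks in its slab. The hypotheses at scale $t$ are stated in this frame and in $t$-units. We require (I2) for $t\ge t_0$, and the others for $t\ge T_0$.
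\begin{itemize}
\item[(I1)] $d_{W_t}(X)\le\eta_t$. The frames at scales $t$ and $t/2$ differ by at most $W_t^{110}\eta_t$, and they coincide if $t\le T_1$.
\item[(I2)] For unit intervals $I$, for $|\zeta|,|x'-y'|\le4W_t$ and for $m\ge0$,
\begin{align*}
\P\Big(\sup_{x\in I,\,y\in\R}[Z(x,y)+2\zeta(y-x)-\zeta^2]>m\Big)&\le Ae^{-m/A},\\
\P\big(X(x',y')+(x'-y')^2<-m\big)&\le Ae^{-m/A}.
\end{align*}
\item[(I3)] For unit intervals $I,J$ at distance at most $4W_t$, and $m\ge1$, we have $\P(\sup_{I\times J}(Z-X)>m\epsilon_t)\le\psi(m)$.
\item[(I4)] Two intervals of length $d$, at distance at most $W_t/100$, fail to be rigid with probability at most $d^{7/5}$.
\end{itemize}

\begin{proposition}\label{start}
There is $t_0$ such that the following holds for all large $A$. For every ratio $T_1/T_0$ there are an arbitrarily large $T_0$ and a $\theta_0>0$ such that the hypotheses hold for $t\le T_1$, for all $\theta_0$-perturbations and all $\mu\in[\mu_1,\mu_2]$.
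\end{proposition}

\begin{proposition}\label{step}
Let $A$ be large, and let $T_1/T_0$ be large in terms of $A,p,r,\mu_1,\mu_2$. If $T>T_1$ and the hypotheses hold for $t<T$, then they can be met for $t=T$.
\end{proposition}

Proposition~\ref{start} is proved in Appendix~\ref{appB}. Secs.~\ref{s53}--\ref{s56} prove Proposition~\ref{step}. There we use $T$-units and write $\eta,W,\epsilon$ for $\eta_T,W_T,\epsilon_T$. Multiplicative constants may now depend on $A,n,p,r,\mu_1,\mu_2$.

\subsection{Uniform bounds and compactness}\label{s53}

Call a frame \emph{admissible} if it is within $\eta^{9/10}$ of the frame at scale $T/2$. By (I1), it is then within $\eta_{\max(t,T_1)}^{4/5}$ of the frame at scale $t$, in $t$-units. So (I2) holds in it with $2A$ in place of $A$, and a slightly smaller range of slopes. Similarly (I3) holds with $2\epsilon_t$ and an extra constant factor.

We also allow a shear by $|\zeta_0|\le5W$, which replaces $X_{s,t}(x,y)$ by
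\[
X_{s,t}(x+\zeta_0s,\,y+\zeta_0t)+2\zeta_0(y-x)+\zeta_0^2(t-s).
\]
It preserves the law of $Y$. At scales $t\le T/n$, it leaves slopes up to $3W_t$ available in (I2) and (I3), and windows of length $W_t/4$ in (I1).

For any $s<t$, let $Z_{s,t}$ be the composition of the dominating kernels over the maximal dyadic slabs in $[s,t]$ of length at most $1/n$.

\begin{lemma}\label{uniform}
In an admissible frame, possibly sheared, there is a variable $U$ with $\P(U>m)\le Ce^{-m/C}$ such that the following holds. Let $0\le s<t\le1$, $|\zeta|\le2W$ and $L=(t-s)^{1/4}(U+C\log(2+|x|+|\zeta|))$. Then
\begin{align}
Z_{s,t}(x,y)&\le-2\zeta(y-x)+\zeta^2(t-s)+L,\label{up}\\
X_{s,t}(x,x+\zeta(t-s))&\ge-\zeta^2(t-s)-L\qquad\text{if }t-s\ge1/W.\label{low}
\end{align}
\end{lemma}

\begin{proof}
Take a union bound in (I2) over dyadic slabs, and over unit intervals, integer slopes and integer endpoints in the units of each slab. For a slab of length $\sigma$, the error is then at most $\sigma^{1/3}(U+C\log((2+|x|+|\z|)/\sigma))$, where $\z=\zeta$. Interpolation between integer slopes gives the upper bound for all slopes. Nearby slopes give an additional linear decay away from the direction $\zeta$. This decay absorbs the logarithms of the intermediate positions in a composition. Each length occurs at most $n$ times in $Z_{s,t}$, so summing gives \eqref{up}.

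For \eqref{low}, cut $[s,t]$ into dyadic slabs whose lengths are comparable to their distance from the nearer end. Follow the straight line, rounded to the grid of each slab, and use superadditivity. In both bounds, the end pieces of bounded microscopic length are controlled because jumps are bounded.
\end{proof}

\begin{lemma}\label{compact}
Consider a sequence of systems satisfying the hypotheses below $T$, with $T/T_0\to\infty$, in admissible and possibly sheared frames. Then $X_{s,t}(x,y)$ and $Z_{s,t}(x,y)$ converge jointly in law to the same directed landscape, locally uniformly on $\{0\le s<t\le1\}$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be a subsequential limit of $X$ at dyadic rational arguments. It has independent increments and satisfies the reverse triangle inequality.

Consider a slab of dyadic length at most $1/n$. By (I1), $\br{h,\mathcal M,g}$ has the same law as for the landscape, for all finitely supported $h,g$. So $\mathcal M$ is a parabolic Airy process in each variable, and Kolmogorov's criterion gives a continuous extension. By (I1) again, the limit of $\sup_{I\times J}X$ has the law of $\sup_{I\times J}\mathcal M$. It is also at least as large, so the two are equal. By (I3), the same holds for the dominating kernel of the slab.

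By \eqref{up}, compositions of the lower kernels and of the dominating kernels over such slabs therefore converge to the composition of $\mathcal M$. They bound $X_{s,t}$ from both sides. Hence $\mathcal M$ obeys metric composition, and from each point it evolves as the KPZ fixed point with narrow wedge data.

By \cite[Thm.~1.1 and Rem.~1.2]{DZ}, a field with independent increments, the reverse triangle inequality and these marginals is the directed landscape. Uniformity in all variables follows by applying Lemma~\ref{uniform} to short pieces at the two ends.
\end{proof}

\subsection{Proof of (I1)}

\emph{A linear model.} Call the dyadic slabs of a fixed length $\asymp\eta^3$ \emph{base slabs}. Work in the units of one of them, and group consecutive labels into cells of about unit length. For a cell $I$, resample all marks at distance more than $W^3$ from $I$. Let $\hat X(x,y)$, $x\in I$, be the resulting step kernel if $|y-x|\le2W$, and $-\infty$ otherwise.

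The resampled evolution departs from the true rule only at distance about $W^3$ or more. By Lemma~\ref{uniform} at this scale, w.o.p.\ its heights there are below $-W^3$, and \eqref{screen} holds with $a=-W^3/2$. On the other hand $S\ge-CW^2$ for $|y-x|\le2W$; this follows from \eqref{low} on shorter slabs. So w.o.p.\ $\hat X=S$ for $|y-x|\le2W$. Define $\hat X_{s,t}$ by composition.

We compare $\hat X$ with $X$ on windows of polynomial size in $1/\eta$. By (I3), w.o.p.\ $Z-X\le\eta^{24}$ on every dyadic slab of length $t/T\in[\eta^3/2,1/2]$, for slopes up to $3W_t$. For steeper steps in a base slab, the crude bound \eqref{up} is not precise enough, so we set $\hat X=-\infty$ there as well. That is, we keep only slopes up to $2W_t$, where $t$ is the base length. Summing the errors and using superadditivity, we get $\hat X_{s,t}\le X_{s,t}+\eta^{20}$.

Conversely, take a dyadic slab of length $t/T$ and $|y-x|\le2W_t$ in its units. Then $X(x,y)\le Z'(x,z)+Z''(z,y)$ for some $z$, where $Z',Z''$ are the dominating kernels of the halves. By (I2) and \eqref{low}, w.o.p.\ $|z-(x+y)/2|\le\sqrt M$. So both halves have slope at most $2W_{t/2}$, and $Z',Z''$ may be replaced by lower kernels. Iterating down to the base slabs gives $X(x,y)\le\hat X(x,y)+\eta^{20}$, in $T$-units.

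We check that $\hat X$ is a linear model in every admissible frame. By Lemma~\ref{uniform} at each scale, on dyadic slabs it satisfies \eqref{up} and \eqref{low} w.o.p., with error $\sqrt M$, for slopes up to $M$. Given a slab of the grid and a slope $|\zeta|\le\eta^{-1/4}$, cut the slab into dyadic pieces of relative length at most $(M/|\zeta|)^3$. The errors add up to at most $C\sqrt M(1+\zeta^2/M^2)$, which gives (H1). For (H2), let $\tilde X$ use only chains that stay within $M^7$ of their starting point, and apply \eqref{up} with $\zeta=\pm1$ before and after an exit. Property (H3) holds by construction. By (I1) and Lemma~\ref{frame}, $\hat X$ is $\eta^{3/4}$-accurate.

\emph{The new frame.} Start from the frame at scale $\sigma_*T$, which is admissible. In it $d^{\sigma_*}\le W\eta$. By Proposition~\ref{RG}(a), $d_W(\hat X_{0,t})\le W^{103}\eta$ for $t=1/2$ and $t=1$.

Compare the case $t=1/2$ with (I1) at scale $T/2$, and use \eqref{diffeo}. This shows that our frame is within $CW^{103}\eta$ of the frame at scale $T/2$. The case $t=1$ gives a $\vt$ with $|\vt|\le CW^{103}\eta$ and $\mathbf t(\hat X_{0,1})=\mathbf t(\vt Y)$. Define the frame at scale $T$ by applying the inverse of $\vt$. It satisfies the second part of (I1).

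In this frame, (I1) and Lemma~\ref{frame} show that $\hat X$ is $W^C\eta$-accurate. Proposition~\ref{RG}(b) gives
\[
d_W(X_{0,1})\le W^C\eta^{1+c}\le\eta,
\]
provided $\kappa$ is small. We use this frame from now on.

\subsection{Parallel solutions}\label{s55}

We prove (I2)--(I4) by contradiction, along a sequence as in Lemma~\ref{compact}. We translate and shear so that the positions and slopes concerned are bounded, and we couple the sequence so that the kernels converge almost surely.

To show that an event has probability $o(1)$, it suffices to show that it cannot occur infinitely often together with auxiliary events of probability close to $1$. So we may assume that $U$ is bounded, argue deterministically, and pass to subsequences. We suppress the index of the sequence. The words ``bounded'', ``$o(1)$'' and ``eventually'' refer to it.

A \emph{solution} is $f_t=\Phi_{0,t}f_0$. Fix a terminal time $t_1\in\{1-1/n,1\}$ and a small dyadic $\sigma$. Put $\rho=W^{1/10}$. The \emph{truncation} of a configuration is the smallest one that agrees with it on $[-\rho,\rho]$. Let $\tilde f$ be the solution started from the truncation of $f_0$. Truncation is needed because we know little about the dynamics at distant densities.

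\begin{lemma}\label{trunc}
Let $z,y$ be bounded, $f_{t_1}(z)\le O(1)$ and $t\le t_1-\sigma$. Eventually $f_t(y)$ and $\tilde f_t(y)$ are equal or both less than $-\rho$.

Moreover, consider a chain from $(x_0,0)$ to $(y,t)$ on a fixed set of times. If $\tilde f_0(x_0)$ plus its $Z$-weight is bounded below, then the chain is bounded.
\end{lemma}

\begin{proof}
By \eqref{sandwich} and \eqref{low}, for $s\le t$ and $|x|\le\rho$,
\begin{equation}\label{parab}
f_s(x)\le\frac{x^2}{t_1-s}+O(1+|x|).
\end{equation}
Apply the screening principle to the truncations of the $f_s$. Discrepancies appear only at $|x|\ge\rho-o(1)$, and the truncations decay faster than any power of $W$ per unit length beyond $\pm\rho$. Use \eqref{up} with $|\zeta|=\rho/(t_1-s)$. The left side of \eqref{screen} is then at most
\[
-\rho^2\frac{t_1-t}{(t_1-s)^2}+O(\rho)<-\rho .
\]
The second statement follows from \eqref{parab} at $s=0$ and \eqref{up}, since $1/t>1/t_1$.
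\end{proof}

Fix $R$. Let $\mathcal G$ be the set of landscape geodesics on $[0,t_1]$ that lie in $[-R,R]$ at time $t_1$ and at some time in $[0,t_1-\sigma]$. By (L1) their starting points are bounded. By (L6) they have finitely many restrictions to $[\sigma/2,t_1-\sigma/2]$. So there are finitely many \emph{junction times} in $[\sigma,t_1-\sigma]$, at which two of them merge or separate.

Call $(x,t)$ \emph{active} for $(f,z)$ if $f_{t_1}(z)\le0$ and $f_t(x)+Y_{t,t_1}(x,z)\ge-o(1)$.

\begin{lemma}\label{parallel}
Fix a dyadic $\tau$. The following holds on events of probability arbitrarily close to $1$. Let $a<b$ be multiples of $\tau$ in $[\sigma,t_1-\sigma]$, with no junction time in $[a,b]$. Let $|x|,|z|\le R$, and let $(x,b)$ be active for both $(f,z)$ and $(f',z)$.

Then, along a subsequence, $x\to\pi(b)$ for some $\pi\in\mathcal G$, and there is a sequence of constants $c$ with the following property. For $t\in\{a+\tau,b\}$ and every sequence $y\to\pi(t)$, eventually $f_t(y)-f'_t(y)=c$.
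\end{lemma}

\begin{proof}
\emph{A rigid pair exists.} Cut a slab of length $\tau$ into $m$ dyadic pieces, with $m$ large, and use their units. By (L1),
\[
\E\sum_J\exp\sup_{x\in I,\,y\in J}\big(Y(x,y)+|x-y|\big)\le C,
\]
where $I,J$ are unit cells. A geodesic in $\mathcal G$ has weight $O(m^{1/3})$ on the slab. By Markov's inequality, with high probability its $m$ displacements sum to at most $C_3m$, with $C_3$ absolute.

Cover each time line by intervals of length $d$, spaced $d/2$ apart. Up to a polynomial factor for the starting point, at most $(C_4/d)^m$ sequences of intervals are compatible with this bound. By (I4) and independence, a sequence has no rigid consecutive pair with probability at most $d^{7m/5}$. Here (I4) applies for large $m$, because the shear is then less than $W/200$ in these units. Fix $d$ so that $C_4d^{2/5}\le1/2$. With probability close to $1$, every $\pi\in\mathcal G$ then passes through the interiors of a rigid pair in every slab of length $\tau$.

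\emph{Sources lie near $\pi$.} By Lemma~\ref{trunc} and \eqref{sandwich}, there is a bounded $x_0$ with $f_b(x)\le f_0(x_0)+Z_{0,b}(x_0,x)$. Also $f_0(x_0)+X_{0,t_1}(x_0,z)\le0$. Since $(x,b)$ is active, the limits of $(x_0,0)$, $(x,b)$ and $(z,t_1)$ lie on a geodesic $\pi\in\mathcal G$. Its restriction to $[a,b]$ is determined by $\pi(b)$, so it is the same for $f'$.

The lower bound in \eqref{sandwich} shows that every sequence $y\to\pi(t)$, $t\in[a,b]$, is active. In particular $\tilde f_t(y)=f_t(y)$. Next, for dyadic rationals $a\le s<t\le b$,
\begin{equation}\label{source}
y\to\pi(t),\quad\tilde f_s(y')+Z_{s,t}(y',y)\ge\tilde f_t(y)-o(1)\quad\Longrightarrow\quad y'\to\pi(s).
\end{equation}
Indeed, trace $y'$ back to time $0$ as above. Its limit lies on a geodesic of $\mathcal G$ through $\pi(t)$, and there is no junction. The same statements hold for $f'$.

\emph{The difference is constant.} Take a rigid pair along $\pi$ inside $[a,a+\tau]$, ending at time $s$. By \eqref{source}, $\tilde f$ and $\tilde f'$ satisfy the first anchoring condition at every sequence $y\to\pi(s)$. The second condition holds because they are at most $O(\rho^2)$ and the shear is small. So $\tilde f_s-\tilde f'_s$ has a common value $c$ along all such sequences.

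Suppose that $\tilde f$ and $\tilde f'+c$ have a discrepancy at $y\to\pi(t)$, with $t>s$. By \eqref{dom} it comes from a discrepancy at some $(y',s)$. Applying \eqref{source} to the solution that is higher at $y'$ gives $y'\to\pi(s)$. This is a contradiction.
\end{proof}

\subsection{Proofs of (I2)--(I4)}\label{s56}

\subsubsection{The new dominating kernel}

Let $t_1=1-1/n$. For a pair of solutions $h,h'$ write $E_t=E(h_t,h'_t)$. Call a pair of unit cells $(J',J)$ \emph{good} if, for all $h,h'$, all $z\in J'$ and all $y\in J$,
\begin{equation}\label{good}
-\infty<E_1(y)\le E_{t_1}(z)+Z_{t_1,1}(z,y)\quad\Longrightarrow\quad E_{t_1}(z)\le(E_0\dm X_{0,t_1})(z)+\epsilon/2 .
\end{equation}
Define
\[
Z^{\rm new}(x,y)=\sup_z\big[Z^y(x,z)+Z_{t_1,1}(z,y)\big].
\]
Here $Z^y(x,z)=X_{0,t_1}(x,z)+\epsilon/2$ if $(z,y)$ lies in a good pair, and $Z^y(x,z)=Z_{0,t_1}(x,z)$ otherwise. By construction $Z^{\rm new}$ dominates $\Phi_{0,1}$, and $Z^{\rm new}\le Z_{0,1}+\epsilon/2$. It is our kernel at scale $T$.

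\begin{lemma}\label{goodlemma}
A bounded pair of cells is good with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Assume the left side of \eqref{good}, and normalize $E_{t_1}(z)=0$. Then $h_1(y)$ and $h'_1(y)$ are bounded above. By Lemma~\ref{trunc} with terminal time $1$, we may replace $h,h'$ by $\tilde h,\tilde h'$.

For any fixed dyadic partition of $[0,t_1]$, \eqref{dom} gives a chain $(x_t)$ ending at $z$ such that
\begin{equation}\label{chain}
E_t(x_t)-E_s(x_s)\le Z_{s,t}(x_s,x_t)
\end{equation}
on each piece $[s,t]$. The chain is bounded by Lemma~\ref{trunc}. Since $E_0(x_0)+X_{0,t_1}(x_0,z)\le0$, its limit lies on a geodesic. By \eqref{parab}, with high probability this geodesic stays in an interval $(-R,R)$ that does not depend on the partition.

Let $f'$ be a solution attaining the infimum $X_{0,t_1}(x_0,z)$, normalized by $f'_{t_1}(z)=0$. Every point $(x_t,t)$ is active for $(f',z)$. It is also active for whichever of $h,h'$ is higher there.

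We now specify the partition. Choose $\sigma$ small and then $\tau$ much smaller. Cut $[\sigma,t_1-\sigma]$ into slabs of length $\tau$. For each maximal run $[a,b]$ of slabs without junction times, merge $[a+\tau,b]$ into one \emph{long} piece. If there are $k$ junction times, at most $3k+1$ slabs of length $\tau$ remain. These and the two end pieces of length $\sigma$ are \emph{short}.

On a long piece, apply Lemma~\ref{parallel} to $f'$ and to the solution $f\in\{h,h'\}$ that is higher at $x_b$. It gives, with no error,
\[
E_b(x_b)-E_{a+\tau}(x_{a+\tau})\le f_b(x_b)-f_{a+\tau}(x_{a+\tau})=f'_b(x_b)-f'_{a+\tau}(x_{a+\tau}).
\]
On a short piece use \eqref{chain} and $X_{s,t}(x_s,x_t)\le f'_t(x_t)-f'_s(x_s)$. For a slab of length $\tau$, the unit of $Z-X$ in (I3) is $\tau^{1/3-1/20}\epsilon$. By a union bound, with high probability $Z-X\le\tau^{1/4}\epsilon$ on $[-R,R]^2$ for all such slabs. The same holds for $\sigma$. Summing over the pieces,
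\[
E_{t_1}(z)-E_0(x_0)\le X_{0,t_1}(x_0,z)+\big(2\sigma^{1/4}+(3k+1)\tau^{1/4}\big)\epsilon .
\]
The number $k$ is finite and does not depend on $\tau$. So the last term is at most $\epsilon/2$ with probability arbitrarily close to $1$.
\end{proof}

\subsubsection{Tails}

As in Lemma~\ref{uniform}, each of the two variables in (I2) is at most $C+n^{-1/3}\sum_{i\le n}U_i$. The $U_i$ are independent, with $\P(U_i>m)\le Ce^{-m/2A}$. Since $n^{1/3}\ge8$, the tail is at most $Ce^{-2m/A}$. This proves (I2) for $m$ above a constant.

For bounded $m$, use Lemma~\ref{compact}, with \eqref{up} to localize $y$. For the landscape the two tails at $m-1$ are at most $\frac12Ae^{-m/A}$, if $A$ is large.

\subsubsection{The gap}

First let $m$ be large. If $(\log m)^3>W^{1/2}$, then $m\epsilon\ge\sqrt m$, and (I3) follows from Lemma~\ref{uniform}.

Otherwise, except with probability $o(\psi(m))$, the optimal chains for $Z_{0,1}$ stay within $(\log m)^3$ of the origin. Then $Z^{\rm new}-X_{0,1}-\epsilon/2$ is at most $n^{-1/4}\epsilon$ times a sum of $n$ independent variables. Each has tail at most $C(\log m)^6\psi(\cdot)$. If the sum exceeds $4m$, then one term exceeds $2m$ or two terms exceed $2m/n$. Both events have probability $o(\psi(m))$. For large $n$ this proves (I3) for $m$ above a constant.

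For bounded $m$, Lemma~\ref{goodlemma} shows that with probability $1-o(1)$,
\[
(Z^{\rm new}-X_{0,1})(x,y)\le\epsilon/2+(Z_{t_1,1}-X_{t_1,1})(z,y),
\]
where $z$ approaches a landscape geodesic from $x$ to $y$. By (L1), $|z|\le C_5(1+\log m)^3$ except with probability $\psi(m)/4$. So the probability in (I3) is at most
\[
\psi(m)/4+C_6n^{4/3}(1+\log m)^3\,\psi(n^{1/4}m/2)+o(1),
\]
with $C_5,C_6$ absolute. This is less than $\psi(m)$ if $n$ is a large absolute constant.

\subsubsection{Rigidity}

By (L3), it suffices to prove rigidity when all geodesics from $I$ to $J$ share a segment. Take $t_1=1$. For small $\sigma,\tau$, with high probability this segment contains a piece $\pi|_{[a,b]}$ as in Lemma~\ref{parallel}. Let $f,f'$ be anchored at $y$ and $y'$, and normalize $f_1(y)=f'_1(y)=0$.

Consider a chain $(x_0,x_b,y)$ with
\begin{equation}\label{witness}
f_0(x_0)+Z_{0,b}(x_0,x_b)+Z_{b,1}(x_b,y)\ge f_1(y).
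\end{equation}
The second anchoring condition and \eqref{up} exclude $\operatorname{dist}(x_0,I)>W$. For the remaining $x_0$, (I3) and Lemma~\ref{uniform} give $Z_{0,b}\dm Z_{b,1}\le X_{0,1}+\epsilon^{2/3}$ w.o.p. The first anchoring condition then forces $x_0\in I$. Since $f_1(y)\ge f_0(x_0)+X_{0,1}(x_0,y)$, the chain converges to a geodesic from $I$ to $J$. Hence $x_b\to\pi(b)$. The same holds with $f'$ or $y'$.

By \eqref{sandwich} such chains exist, so $(\pi(b),b)$ is active for $(f,y)$ and $(f',y)$. Lemma~\ref{parallel} gives $c$ such that $f$ and $f'+c$ have no discrepancy near $\pi(b)$. A discrepancy at $y$ or $y'$ would come from one at some $(x_b,b)$. The solution that is higher there would satisfy \eqref{witness}, so $x_b\to\pi(b)$, a contradiction. Thus $f_1-f'_1=c$ at both points. This proves (I4) and Proposition~\ref{step}. \qed

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

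Fix $A$ large, choose $T_1/T_0$ by Proposition~\ref{step}, and then choose $T_0,\theta_0$ by Proposition~\ref{start}. The hypotheses hold at every scale. By (I1) the frames converge, and the limit $(\alpha,\lambda,v,b)$ is admissible at all large scales.

In this frame, Lemma~\ref{compact} shows that $X$ and $Z$ converge to the same directed landscape along dyadic $T$. Scale invariance extends this to all $T$ and all time horizons. The theorem now follows from \eqref{sandwich}, because \eqref{up} localizes the suprema for data of at most linear growth.

The two limits in the corollary are the one-point laws of \eqref{fp} for narrow wedge and flat data \cite{MQR}. For step data, (I2) holds uniformly in $\mu$. Comparing directions at distance of order $T^{-1/3}$ gives
\[
v(\mu')=v(\mu)-b(\mu)(\mu'-\mu)+O((\mu'-\mu)^2).
\]
So $b=-v'$ has the intermediate value property. For large $T_0$ it is close to the mean spacing of the TASEP in direction $\mu$, which runs through $(1,\infty)$ as $\mu$ runs through $(0,p)$. \qed

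\appendix
\section{Proofs of the estimates on the landscape}\label{appA}

We may enlarge $R$, so we assume that it is large.

\subsection{Proof of Lemma~\ref{dens}}

Let $F$ be the distribution function of $\br{h,Y,g}$, and let $m=\sup_{x,y}[h(x)+g(y)-(x-y)^2]$. For $s\ge R$, cut $[-R,R]^2$ into squares of side $s^{-12}$. The Tracy--Widom lower tail and (L1) show that $Y+(x-y)^2\le-s-1$ on one square with probability at least $e^{-Cs^3}$. By association, $F(m-s-1)\ge\exp(-s^C)$.

By log-concavity, $(\log F)'$ is nonincreasing, and so it is at most $s^C$ on $[m-s,\infty)$. Also $F(m-s)\le Ce^{-s}$. Hence $F'=F\cdot(\log F)'$ has total variation at most $2\int(\log F)'\,dF\le R^C$. For the last claim, compare each density with its difference quotient at scale $\ep^{1/2}$. \qed

\subsection{Finite rank}

\begin{lemma}\label{rank}
With probability at least $1-Ce^{-R}$, the kernel $Y$ on $[-R,R]^2$ is a maximum of $R^C$ kernels of rank one.
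\end{lemma}

\begin{proof}
Use $m=\lceil R\rceil$ equal slabs. By (L1), the geodesics stay in $[-R^2,R^2]$. Cut this interval into $N$ cells of length $d=R^{-C}$. Call two cells at consecutive times \emph{bad} if two disjoint geodesics join them. By (L3), the expected number of cell sequences with all pairs bad is at most $N^{m+1}(md)^{7m/5}\le e^{-R}$. So every geodesic passes through a pair that is not bad. The kernel of chains through a given such pair has rank one.
\end{proof}

\subsection{Proof of Lemma~\ref{feller}}

It suffices to bound the total variation distance by $C/R$ when $\ep\le R^{-C}$. Condition on the second half of the time interval, and apply (L1) and Lemma~\ref{rank} to it. After rescaling and replacing $R$ by a power, it remains to compare the laws of
\[
(m_j)_{j\le R}=(\br{h,Y,g_j})_j\qquad\text{and}\qquad(m'_j)_{j\le R}=(\br{h',Y,g_j})_j,
\]
for fixed $g_j$ supported in $[-R,R]$. Let $\pi_j$ be a geodesic for $m_j$. Write $h_t=h\dm Y_{0,t}$ and $g_{j,t}=Y_{t,1}\dm g_j$.

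\emph{Thin slabs.} Let the functions $a_i$ have supports in $[-R^2,R^2]$ that are $d'$ apart, and let them depend only on the landscape outside $[t-\sigma,t]$. Let $\sigma$ be a large power of $d'/R$. By (L1), with high probability geodesics move much less than $d'$ in this slab. Condition on the outside and use (L2). Up to an error $Ce^{-R}$, the variables $\br{h_{t-\sigma},Y_{t-\sigma,t},a_i}$ are then independent. Lemma~\ref{dens} applies to each, with constant $\sigma^{-C}$.

Apply this to restrictions of $g_{j,t}$ to two separated intervals. If $\ep_1$ is a large power of $d'/R$, it gives the following for $t\in[1/4,3/4]$, except with probability $d'+R^Ce^{-R}$:
\begin{equation}\label{tie}
\text{all $\ep_1$-near maximizers of $h_t+g_{j,t}$ lie within $d'/4$ of $\pi_j(t)$.}
\end{equation}
Here $d'$ will be a fixed negative power of $R$.

\emph{A good time.} Take $R^4$ equally spaced times $t_l\in[1/4,3/4]$, cells of length $d=R^{-C}$, and $d'=d/R^7$. Choose the offset of the cells by averaging. Then, except with probability $C/R$, all $\pi_j(t_l)$ are at distance at least $d'$ from the cell boundaries, and \eqref{tie} holds at all these times.

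By (L3), except with probability $(CR^6/d)^5(R^4d)^{28/5}\le1/R$, no five cells at five of these times have all four consecutive pairs bad.

Suppose that $\pi_i$ and $\pi_j$ share a cell at five times. They then meet after the first of these times. Exchanging their initial parts and using \eqref{tie}, we see that they share a cell at all earlier times $t_l$. So for each $i,j$ there are at most eight $l$ such that they share a cell at $t_l$ but not at all of $t_{l+1},\dots,t_{l+4}$. Hence there is a fixed $l$ for which, except with probability $C/R$, this happens for no $i,j$.

\emph{Conclusion.} Let $\mathbf I_j$ be the sequence of cells of $\pi_j$ at $t_l,\dots,t_{l+4}$. Distinct sequences have distinct first cells. Shrink the first cell by $d'/2$ at each end. The kernel of chains through $\mathbf I_j$ has rank one, say $a_{\mathbf I_j}(x)+b_{\mathbf I_j}(y)$.

Take $\sigma$ to be a large power of $\ep_1$, and $\ep$ a large power of $\sigma$. By (L1), $h_{t_l}$ and $h'_{t_l}$ are within $\ep_1/4$ of $h_{t_l-\sigma}$ on $[-R^2,R^2]$. By \eqref{tie}, the $\mathbf I_j$ can therefore be read off from the landscape outside $[t_l-\sigma,t_l]$, and
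\[
m_j=\br{h_{t_l-\sigma},Y_{t_l-\sigma,t_l},a_{\mathbf I_j}}+c_j,\qquad m'_j=\br{h'_{t_l-\sigma},Y_{t_l-\sigma,t_l},a_{\mathbf I_j}}+c_j .
\]
The $c_j$ are also determined by the outside. The brackets for distinct sequences are conditionally independent, up to the error above, and $|h_{t_l-\sigma}-h'_{t_l-\sigma}|\le R^C\ep^{1/4}$. Applying Lemma~\ref{dens} to each bracket completes the proof. \qed

\subsection{Proof of Lemma~\ref{count}}

Let $G$ be a Brownian motion. By a union bound we may work on an interval of length $1$. Rescale so that $r=1$, and put $s_i=G(i)+\sup_{[i,i+1]}h$. With the required probability, $G$ oscillates by at most $R$ on each cell. Then there is an integer $a$, in a fixed range of length $Ce^R$, such that all $s_i\le a$ and every near maximal cell has $s_i\ge a-4R$.

Fix $a$ and a residue class of $i$ modulo $\lceil R^6\rceil$. Given the past, the next $s_i$ is Gaussian with variance at least $2R^6$. So either $\P(s_i\ge a-4R)\le e^{-R^2}$, or
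\[
\P(a-4R\le s_i\le a)\le\P(s_i>a).
\]
Thus $R^2$ visits to $[a-4R,a]$ occur before $a$ is exceeded with probability at most $2^{-R^2}+Ce^{R-R^2}$. A union bound proves this case.

By (L4), the conclusion holds for $G=Y(\cdot,y)$. By a union bound over a fine grid and (L1), it holds for all $y\in[-R,R]$ at once.

Now let $G=Y\dm g$ and use Lemma~\ref{rank}. For each rank one term that is attained at a near maximizing pair, choose one such pair $(x_j,y_j)$. If $(x,y)$ is another near maximizing pair for that term, then $x$ is a near maximizer of $h+Y(\cdot,y_j)$ with twice the tolerance. There are at most $R^C$ terms. \qed

\subsection{Proof of Lemma~\ref{frame}}

The parameters $\vt_1,\vt_3,\vt_4$ change $Y$ pathwise by at most $R^C|\vt|$ in expectation. By scale invariance, it remains to show that $F(t)=\P(\br{h,Y_{0,t},g}\le a)$ is $R^C$-Lipschitz on $[1/2,3/2]$.

Let $Q_t$ be the semigroup of \eqref{fp}. The $k$th difference of $F$ with step $s$ is obtained by applying $(Q_{t/k+s}-Q_{t/k})^k$ to an indicator. Put $R'=R+2\log(1/s)$. Up to an error $O(s^2)$, we may restrict profiles to $[-R'^2,R'^2]$ between the factors. By (L1) and Lemma~\ref{feller}, each factor then has norm at most $R'^Cs^c$ on bounded functions. For a fixed large $k$, the $k$th difference is thus at most $R^Cs^{3/2}$. Marchaud's inequality gives the Lipschitz bound. \qed

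\section{Proof of Proposition~\ref{start}}\label{appB}

We first verify the hypotheses for the TASEP, with room to spare. Here $X=S=Z$ is, up to an affine change, the passage time of the Sepp\"al\"ainen--Johansson model. In a suitable frame it converges to the directed landscape, together with its geodesics \cite{DV}. We use this frame for all $t\le T_1$. Then (I3) is trivial, and (I1) holds for large $T_0$.

\emph{Tails.} For step data, the time $G(m,l)$ of the $m$th jump of the $l$th particle is a geometric last passage time \cite{J}. Its limit shape has the form $g(m,l)=\min_s[ma(s)+lb(s)]$, with $a,b$ smooth. Rains's identity \cite{R} (see also \cite{EJS}) gives
\[
\log\E e^{\delta G(m,l)}\le\int_{s-\delta/2}^{s+\delta/2}[ma(s')+lb(s')]\,ds'\qquad\text{for all }m,l .
\]
Take $\delta=t^{-1/3}$, and choose $s$ so that the resulting line is parallel to the tilt $\zeta$. This line is within $O(t^{1/3})$ of a tangent to the shape. Markov's inequality gives the first bound in (I2) for each fixed $x,y$, as long as $|\zeta|^3\le t^{1/3}$. The second bound follows from
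\[
\P(G(m,l)\le g(m,l)-xl^{1/3})\le Ce^{-cx^3},
\]
which holds uniformly for $m/l$ in a compact subset of $(0,\infty)$ \cite[Thm.~1.1]{BDMMZ}.

To bound the supremum in (I2), extend a maximizing pair $(x,y)$ along the slope $\zeta$, to a fixed point at time $-1$ and an integer point at time $2$. The extensions are independent of the slab. With probability at least $1/4$, they lose at most a constant. Now sum the pointwise bounds for duration $3$ over the integer endpoints, using the slopes $\zeta\pm1$ for decay.

\emph{Rigidity.} Since $\Phi f=f\dm X$, a pair $(I,J)$ is rigid if $X$ has rank one on $I\times J$. By (L3), it suffices to show that this holds with probability $1-o(1)$ on the event that the limiting geodesics share a segment.

View each particle as a queue with Bernoulli service. Prescribe the jump times of one distant particle, whose trajectory approximates the scaled time line $-1$. We do this in two coupled ways. The first is a Bernoulli process. The second is the departure process of a queue that uses the first as its service and has independent Bernoulli arrivals of smaller intensity. The joint law of this pair is preserved from each particle to the next \cite{MP}.

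Take intensities $\pm Bt^{-1/3}$ away from the value corresponding to $\mu$. The two solutions then converge to landscape evolutions of Brownian motions with opposite drifts of order $B$. Their optimal paths start in a tight set. Otherwise, by path crossing, their increments would be bounded on one side by those from arbitrarily distant point sources, contradicting their known drifts.

Along any later particle, the difference of the two solutions has the increments of the running maximum of a random walk with drift of order $t^{-1/3}$. So on a window of order $t^{2/3}$,
\begin{equation}\label{noatom}
\P\big(0<\text{its increase}\le o(t^{1/3})\big)\to0 .
\end{equation}

Choose $B$ large. With high probability, the optimal paths of the two solutions to points near the shared segment then pass on opposite sides of $I$. By \cite{B1}, the times at which a fixed geodesic is the endpoint of two disjoint geodesics have Hausdorff dimension $1/3$. So the segment contains a point without this property. By overlap convergence, all geodesics from a bounded set at time $-1$ to a neighborhood of that point meet. The limiting difference is constant on this neighborhood.

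Choose a piece of a particle trajectory, from a fixed countable family in scaled coordinates, that crosses the segment inside this neighborhood. By \eqref{noatom}, the lattice difference is exactly constant on it with probability $1-o(1)$. By path crossing, the passage times from all $x\in I$ then have the same increments on this piece. All geodesics from $I$ to $J$ cross it, so $X$ has rank one on $I\times J$.

\emph{Perturbation.} Now fix $T_0$ and $T_1$. For the perturbed rule let $Z$ be the composition of the one-step kernels. Each variable in (I2) and (I3) is bounded above by a constant depending on $T_1$. Its positive part depends on a bounded number of marks, and so do the events in (I1) and (I4). With probability $1-O(\theta)$ none of these marks is exceptional, and all quantities agree with those of the TASEP. So the hypotheses hold for small $\theta$.

For fixed $T_1$, a small change of $\mu$ only shifts the kernels slightly. The same $T_0,\theta_0$ therefore work near each direction, and compactness of $[\mu_1,\mu_2]$ completes the proof. \qed

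\end{document}
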